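# Sharp character bounds and cutoff for all conjugacy classes of finite classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite quasisimple classical group of dimension $n$, and let $g\in G$ have support $s$. We prove that $|\chi(g)|\le\chi(1)^{1-(1-o(1))s/n}$ for every irreducible character $\chi$, uniformly in $g$, $\chi$ and the field. This gives the optimal constant in the uniform character bound of Larsen and Tiep. It follows that every sequence of conjugacy class walks on finite simple groups of Lie type has cutoff, provided its mixing time tends to infinity. The cutoff time is $n/s$. On symplectic forms it is $n/2s$.

## 1. Introduction

Throughout, $G$ is one of $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\mathrm{Spin}^\pm_n(q)$. In the last case, if $q$ is even, then $n$ is even and $G=\Omega_n^\pm(q)$. Let $V$ be the natural $n$-dimensional module over $\overline{\mathbb F}_q$. The *support* of $g\in G$ is
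$$\operatorname{supp}(g)=n-\max_\zeta\dim\ker(g-\zeta).$$
It is also well defined on central quotients of $G$, which include the simple classical groups.

### Previous results

Hildebrand [Hi] proved that the random transvection walk on $\mathrm{SL}_n(q)$ has cutoff at time $n$. He [He] proved that transvections mix the symplectic forms on $\mathbb F_q^n$ with cutoff at time $n/2$. Both proofs use exact character values at a transvection. To treat all conjugacy classes one needs a general character bound with the right exponent. The best known bounds are these.

* Bezrukavnikov, Liebeck, Shalev and Tiep [BLST], and Taylor and Tiep [TT], proved bounds $|\chi(g)|\le f(n)\chi(1)^{\alpha}$, often with optimal $\alpha$. They work in good characteristic, mainly for elements whose centralizer lies in a proper Levi subgroup. The factor $f(n)$ grows rapidly, so the resulting mixing theorems need $q$ large in terms of $n$.
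* Guralnick, Larsen and Tiep [GLT1, GLT2] proved that for each $\epsilon>0$ there is $\alpha>0$ such that $|C_G(g)|\le|G|^\alpha$ implies $|\chi(g)|\le\chi(1)^\epsilon$.
* Larsen and Tiep [LT] proved $|\chi(g)|/\chi(1)\le\chi(1)^{-\sigma_0\operatorname{supp}(g)/n}$ for all $G,g,\chi$, where $\sigma_0$ is a very small absolute constant. This determines mixing times up to a constant factor.

Cutoff for broad families of classes is known for symmetric groups [BS, OTT] and compact classical groups [CL]. To my knowledge, no such result was known for finite classical groups over a fixed field.

### New results

**Theorem A.** *There is an absolute constant $C$ such that, for every $G$ as above, every $g\in G$ and every $\chi\in\operatorname{Irr}(G)$,*
$$\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-(1-Cn^{-1/4})\operatorname{supp}(g)/n}.$$

Thus $\sigma_0$ can be replaced by $1-o(1)$, and this is best possible. Indeed, let $\chi$ be the nontrivial constituent of the permutation character of $\mathrm{SL}_n(q)$ on lines, and let $g$ be unipotent of any support $s\le n-2$. Then
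$$\frac{\chi(g)}{\chi(1)}=\frac{q^{n-s}-q}{q^n-q}=\chi(1)^{-(1+O(1/n))s/n}.$$
In the other families, a constant larger than $1$ would contradict part (i) of the next theorem.

In the following statements $\varepsilon_n=C'n^{-1/4}$, $\beta_n=q^{-c_0n^{3/4}}$ and $n\ge n_0$, for suitable absolute constants $C',c_0,n_0>0$.

**Theorem B.** *Let $S$ be a central quotient of $G$. Let $X=g_1\cdots g_t$, where the $g_i$ are independent and uniform in conjugacy classes whose supports sum to $\Sigma$.*

1. *If $\Sigma\le(1-\varepsilon_n)n$, the total variation distance of $X$ from uniform is at least $1-\beta_n$.*
2. *If $\Sigma\ge(1+\varepsilon_n)n$, the total variation and $L^2$ distances of $X$ from uniform are at most $\beta_n$.*
3. *If $x\in S$ and $\Sigma+\operatorname{supp}(x)\ge(2+\varepsilon_n)n$, then $\big||S|\,\mathbb P(X=x)-1\big|\le\beta_n$.*

We refer to these as parts (i)–(iii). For example, a class of support at least $(1+\varepsilon_n)n/2$ mixes in two steps. The cube of a class of support at least $(2+\varepsilon_n)n/3$ is all of $S$.

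**Corollary C.** *Fix $0<\alpha<1$. For large $n$, the walk on $S$ generated by any class of support $s\ge1$ satisfies*
$$(1-\varepsilon_n)\,n/s<t_{\rm mix}(\alpha)\le\lceil(1+\varepsilon_n)\,n/s\rceil .$$
*Every sequence of conjugacy class walks on finite simple groups of Lie type with $t_{\rm mix}(1/4)\to\infty$ has cutoff.*

**Corollary D.** *Let $n$ be even. Consider the walk driven by a class of $\mathrm{SL}_n(q)$ of support $s$ on the symplectic forms of a fixed Pfaffian. After $t$ steps its total variation distance from uniform is at least $1-\beta_n$ if $ts\le(\frac12-\varepsilon_n)n$, and at most $\beta_n$ if $ts\ge(\frac12+\varepsilon_n)n$.*

For transvections this recovers the cutoffs of [Hi] and [He], although those papers obtain a narrower window for that class. We also obtain the asymptotically optimal form of the Guralnick–Larsen–Tiep theorem.

**Corollary E.** *If $0\le\alpha\le1$ and $|C_G(g)|\le|G|^\alpha$, then $|\chi(g)|\le\chi(1)^{\sqrt\alpha+\varepsilon_n}$ for all $\chi\in\operatorname{Irr}(G)$.*

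### Method

The main step is the following estimate.

**Theorem F.** *For all $G,g,\chi$, we have $|\chi(g)|\le q^{O(n^{3/2})}\chi(1)^{1-\operatorname{supp}(g)/n}$.*

Write $g=\sigma u$ for the Jordan decomposition. We express $\chi(g)$ as an inner product of two functions on the unipotent elements of $C_G(\sigma)$, and expand both in generalized Green functions. These are labelled by representations of Weyl groups. The labels coming from $u$ contain the sign character of a large reflection subgroup. If $\chi(1)$ is small, the labels coming from $\chi$ contain the trivial character of another large reflection subgroup. Each reflection common to the two subgroups saves a factor $q$ in the inner product.

Theorem A then follows by two amplification arguments. The use of tensor powers is taken from [GLT1, GLT2], and the use of products of random conjugates from [LT]. Wave front sets were used for character bounds in [BLST].

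## 2. Conventions and quoted results

Logarithms are to base $q$, implied constants are absolute, and $\|\cdot\|$ is the Euclidean norm. We assume that $n$ is large. For bounded $n$, Theorems A and F are trivial once the constants are increased.

### 2.1. The groups

We use a connected reductive group $\mathbf G$ acting on $V$, with Frobenius map $F$, in characteristic $p$. For $\mathrm{SL}_n(q)$ put $\epsilon=1$, and for $\mathrm{SU}_n(q)$ put $\epsilon=-1$. In these two cases take
$$\mathbf G=\{(x,z)\in\mathrm{GL}_n\times\mathbb G_m:\det x=z^{q-\epsilon}\},$$
with the usual Frobenius map on $x$ and with $z\mapsto z^{\epsilon q}$. Then $\mathbf G^F=G\times C_{q-\epsilon}$, and we extend characters trivially over the cyclic factor. In the other cases take $\mathrm{Sp}_n$, $\mathrm{Spin}_n$ ($q$ odd), or the connected group $\mathrm{SO}_n$ ($q$ even), so that $\mathbf G^F=G$.

Centralizers of semisimple elements of $\mathbf G$ are connected. There are two cases.

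* **Case I: type A, or $q$ odd.** Here $p$ is good, and $\mathbf G$ is a central cover of $\mathrm{GL}(V)$, $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$ of degree prime to $p$.
* **Case II: symplectic or orthogonal type, $q$ even.** Here the centre of $\mathbf G$ is trivial. Centralizers of semisimple elements, in $\mathbf G$ and in its dual, are Levi subgroups.

Put $\delta=1$ in type A and $\delta=\frac12$ otherwise, so $\dim\mathbf G=\delta n^2+O(n)$. The *column partition* of a unipotent map is the transpose of its Jordan type. For $g=\sigma u$, let $V_\zeta$ be the eigenspaces of $\sigma$ and let $\mu^\zeta$ be the column partition of $u$ on $V_\zeta$. Let $\mu$ be the list of all parts of all $\mu^\zeta$. Then $\sum\mu_i=n$ and $\max\mu_i=n-\operatorname{supp}(g)$. The centralizer formulas [LiS] give
$$\dim C_{\mathbf G}(g)=\delta\|\mu\|^2+O(n),\qquad \log|C_{\mathbf G^F}(g)|=\delta\|\mu\|^2+O(n).\tag{1}$$

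The group $\mathbf G^F$ has $q^{O(n)}$ conjugacy classes [FG]. Nontrivial irreducible characters of $G$ have degree at least $q^{n/4}$ [LaS].

Let $A_\chi$ be the degree of the degree polynomial of $\chi$. This polynomial is a power of $q$ times $O(n\log n)$ cyclotomic polynomials, divided by an integer of size $2^{O(n)}$. Since $\Phi_j(q)\ge q^{\deg\Phi_j}/4$,
$$\log\chi(1)\ge A_\chi-O(n^{3/2}).\tag{2}$$

### 2.2. Generalized Green functions

Let $\mathbf H$ be the centralizer of a semisimple element of $\mathbf G^F$, or an $F$-stable Levi subgroup of $\mathbf G$. A *pair* $\iota$ consists of a unipotent class $\mathcal O_\iota$ of $\mathbf H$ and an irreducible equivariant local system on it.

The generalized Springer correspondence [L1] attaches to $\iota$ a cuspidal datum $(\mathbf L,\mathcal O_0,\mathcal E_0)$ and an irreducible representation $E_\iota$ of $W=N_{\mathbf H}(\mathbf L)/\mathbf L$. Pairs with the same datum form a *block*. The group $W$ acts as a reflection group on the complexified cocharacter space $Y$ of $Z^\circ(\mathbf L)$. Let $\hat\iota$ be the pair in the same block with $E_{\hat\iota}=E_\iota\otimes\mathrm{sgn}$.

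Each $F$-stable pair gives a unipotently supported class function $Q_\iota$ on $\mathbf H^F$. It is a suitably scaled characteristic function of the intersection cohomology complex of $\iota$. We use the following facts, which hold for all $q$.

**(G1)** [L2, §24] If $Z$ is a closed $F$-stable union of unipotent classes, the $Q_\iota$ with $\mathcal O_\iota\subseteq Z$ form a basis of the class functions supported on $Z^F$.

We say that $Q_\iota$ *occurs* in a function if its coefficient in this basis is nonzero.

**(G2)** [L2, 24.3] Different blocks are orthogonal. Within a block,
$$\langle Q_\iota,Q_\kappa\rangle=\frac1{|W|}\sum_{w\in W}\frac{\operatorname{tr}(w\phi,E_\iota)\,\overline{\operatorname{tr}(w\phi,E_\kappa)}}{\det(q-w\phi\mid Y)}.$$
Here $\phi$ denotes the finite order operators induced by $F$. The denominator is the order of the torus $Z^\circ(\mathbf L)^{wF}$.

**(G3)** [L1, 8.3 and 9.5] Suppose that $\mathbf M\supseteq\mathbf L$ is a Levi subgroup of $\mathbf H$, and that $E_\iota$ has a nonzero vector fixed by $N_{\mathbf M}(\mathbf L)/\mathbf L$. Then $\overline{\mathcal O_\iota}$ contains the induced class $\operatorname{Ind}_{\mathbf L}^{\mathbf M}\mathcal O_0$.

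In Case I, let $\Gamma_e^{\mathbf H}$ be the generalized Gelfand–Graev character attached to a nilpotent element $e\in\operatorname{Lie}(\mathbf H)^F$. We identify nilpotent orbits with unipotent classes.

**(G4)** (Case I; [L4, §§7–8], [Ta, Theorem 11.13]; see also [DLM, §6].) For each $F$-stable $\iota$ there is a linear combination $\Gamma_\iota$ of the $\Gamma^{\mathbf H}_e$, $e\in\mathcal O_\iota^F$, with the following properties. First, $\langle\Gamma_\iota,Q_{\hat\iota}\rangle\ne0$. Second, for $\kappa\neq\iota$, we have $\langle\Gamma_\iota,Q_{\hat\kappa}\rangle=0$ unless $\mathcal O_\iota\subseteq\overline{\mathcal O_\kappa}\setminus\mathcal O_\kappa$.

This requires $p$ to be *acceptable* for $\mathbf H$, which our choice of $\mathbf G$ ensures. The prime is good, and the character and cocharacter lattices modulo roots and coroots have no $p$-torsion. The trace form of $V$ is nondegenerate on $\operatorname{Lie}\mathbf H$. Finally, $p$ is very good for the Levi subgroups in cuspidal data.

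**(G5)** (Case I; the wave front set theorem, [L4, Theorem 11.2], [Ta, §14].) If $\chi\in\operatorname{Irr}(\mathbf G^F)$ and $\langle\chi,\Gamma_e^{\mathbf G}\rangle\ne0$, then $\dim(\mathbf G\cdot e)\le2A_\chi$.

In Case II all Levi subgroups have connected centre, so Shoji's theorems apply. Write $R$ and ${}^*R$ for Lusztig induction and restriction.

**(G6)** (Case II; [L3], [S2, Theorem 4.2]; see also [DLM, §3].) Let $\mathbf K$ be an $F$-stable Levi subgroup of $\mathbf H$. Suppose that $Q_\iota$ occurs in $R_{\mathbf K}^{\mathbf H}Q_\kappa$, or that $Q_\kappa$ occurs in ${}^*R_{\mathbf K}^{\mathbf H}Q_\iota$. Then $\iota$ and $\kappa$ have a common cuspidal datum, and $E_\kappa$ occurs in the restriction of $E_\iota$.

Unipotent characters of symplectic and orthogonal groups are labelled by symbols [Ca, §13.8]. A symbol has an associated bipartition $(\alpha,\beta)$, obtained by subtracting $0,1,2,\dots$ from each of its two rows.

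**(G7)** (Case II; [S1, II, Theorem 3.2]; see [S3, 1.5–1.8, 2.1, 3.1].) Suppose that $Q_\iota$ occurs in the restriction of a unipotent character $\psi$ to unipotent elements. For a symplectic or orthogonal group, $E_\iota$ is labelled by the bipartition of a symbol with the same multiset of entries as the symbol of $\psi$. For general linear and unitary factors of a Levi subgroup, $E_\iota$ is labelled by the partitions that label $\psi$.

## 3. Labels and Jordan types

Fix $g=\sigma u\in G$ and $\chi\in\operatorname{Irr}(G)$, and put $\mathbf H=C_{\mathbf G}(\sigma)$. The image of $\mathbf H$ in $\mathrm{GL}(V)$ is a direct product of *factors* of two kinds.

* There is a factor $\mathrm{GL}(V_\zeta)$ for each eigenvalue $\zeta$ in type A, and for each pair $\{\zeta,\zeta^{-1}\}$ with $\zeta^2\ne1$ in the other types. For these factors put $c=1$.
* Outside type A, there is a factor $\mathrm{Sp}(V_\zeta)$ or $\mathrm{SO}(V_\zeta)$ for each eigenvalue with $\zeta^2=1$. For these put $c=2$.

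Each factor accounts for exactly $1/(c\delta)$ eigenvalues. In a sum over $\zeta$, all parameters refer to the factor belonging to $\zeta$.

Fix a block of $\mathbf H$. By the classification of cuspidal pairs [L1, §§10–14], it has the following form on each factor. The Levi subgroup $\mathbf L$ is of type $\mathrm{GL}_d^{\,k}$ times a classical group of dimension $N_0$, where
$$\dim V_\zeta=cdk+N_0,$$
and $N_0=0$ if $c=1$. The class $\mathcal O_0$ is distinguished. It is therefore regular in each $\mathrm{GL}_d$, and each Jordan block size occurs at most twice in its classical part. The column partition $\rho$ of that part thus satisfies
$$\textstyle\sum\rho_i=N_0,\qquad\rho_1=O(\sqrt n).\tag{3}$$
The corresponding factor of $W$ is $S_k$ if $c=1$, and is the Weyl group $B_k$ or $D_k$ if $c=2$.

For a composition $\gamma$ of $k$, put
$$W_\gamma=\prod S_{\gamma_i}\quad(c=1),\qquad W_\gamma=\prod D_{\gamma_i}\quad(c=2).$$
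This subgroup has $c\sum\binom{\gamma_i}2$ reflections. When $c=2$ it is normalized by all sign changes. We use the same notation for the product of these subgroups when one composition is given for each factor.

If $\gamma$ is a partition, define a partition $m(\gamma)$ of $\dim V_\zeta$ by
$$m(\gamma)_i=c\,\gamma_{\lceil i/d\rceil}+\rho_i .$$

**Lemma 1.** *For each pair $\kappa$ in the block there are partitions $\gamma$, one for each factor, such that $E_\kappa|_{W_\gamma}$ contains the sign character and the column partition of $\mathcal O_\kappa$ on each $V_\zeta$ is dominated by $m(\gamma)$.*

*Proof.* On each factor we find $\gamma$ such that $E_\kappa$ contains the sign character of $W_\gamma$ and also has a nonzero vector fixed by a parabolic subgroup of type $\prod S_{\gamma'_j}$. Here a prime denotes transposition.

For $S_k$, take $\gamma$ to be the transpose of the label of $E_\kappa$.

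For $B_k$ and the label $(\alpha,\beta)$, take $\gamma=\alpha'\cup\beta'$. The representation is induced from $B_{|\alpha|}\times B_{|\beta|}$, and the inducing representation contains the sign character of $W_\gamma$. The restriction to $S_k$ is $\operatorname{Ind}(\alpha\boxtimes\beta)$. This contains the representation labelled by $\alpha+\beta=\gamma'$, which has a nonzero $\prod S_{\gamma'_j}$-fixed vector.

For $D_k$, restrict from $B_k$. If the restriction splits, its two constituents are conjugate by a sign change. Such a conjugation preserves $W_\gamma$ and sends the parabolic subgroup to one of the same type.

Now apply (G3), with $\mathbf M$ of type $\prod_j\mathrm{GL}_{d\gamma'_j}$ times the classical part of $\mathbf L$. The induced class is regular in each linear factor, so its column partition on $V_\zeta$ is $m(\gamma)$. It lies in $\overline{\mathcal O_\kappa}$, which gives the dominance. ∎

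## 4. Labels and character degrees

For a class function $f$, let $f_\sigma$ be the function on the centralizer of $\sigma$ that equals $f(\sigma v)$ at unipotent elements $v$ and vanishes elsewhere. Given a block of $\mathbf H$ and compositions $\lambda$, one for each factor, put
$$\ell(\lambda)=\sum_\zeta\big(c\sqrt d\,\|\lambda\|+N_0\big).$$

**Proposition 2.** *If $Q_\iota$ occurs in $\chi_\sigma$, there is $\lambda$ such that $E_\iota$ has a nonzero $W_\lambda$-fixed vector and*
$$\log\chi(1)\ge\frac\delta2\big(n^2-\ell(\lambda)^2\big)-O(n^{3/2}).$$

### 4.1. Proof in Case I

We first show that, for nilpotent $e\in\operatorname{Lie}(\mathbf H)^F$,
$$\langle\chi_\sigma,\Gamma_e^{\mathbf H}\rangle\ne0\quad\Longrightarrow\quad\langle\chi,\Gamma_e^{\mathbf G}\rangle\ne0.\tag{4}$$
The argument is the linear case of the Glauberman correspondence. Compare the Kawanaka characters of [BDT].

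Choose an $F$-stable cocharacter of $\mathbf H$ associated with $e$. It has weights $j-1,j-3,\dots,1-j$ on each Jordan block of size $j$, so it is also associated with $e$ in $\mathbf G$. Let $\mathbf U\le\mathbf G$ be generated by the root subgroups of weight at most $-2$. Put $U=\mathbf U^F$ and $U_0=C_U(\sigma)$.

Define a linear character of $U$ by $\vartheta(x)=\psi_0(\operatorname{tr}(e\bar x))$. Here $\bar x$ is the image of $x$ in the weight $-2$ space of the Lie algebra, and $\psi_0$ is a fixed nontrivial additive character of $\mathbb F_q$. By construction, $\Gamma_e^{\mathbf G}$ and $\Gamma_e^{\mathbf H}$ are positive multiples of $\operatorname{Ind}_U^{\mathbf G^F}\vartheta$ and $\operatorname{Ind}_{U_0}^{\mathbf H^F}\vartheta$. The element $\sigma$ normalizes $U$ and fixes $\vartheta$.

Consider the map $U\times U_0\to\sigma U$ given by $(x,y)\mapsto x\sigma yx^{-1}$. By uniqueness of Jordan decomposition, its nonempty fibres have size $|U_0|$. It is therefore onto. Also $\vartheta(\sigma^{-1}x\sigma yx^{-1})=\vartheta(y)$. Hence
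$$\frac1{|U|}\sum_{x\in U}\chi(\sigma x)\overline{\vartheta(x)}=\frac1{|U_0|}\sum_{y\in U_0}\chi(\sigma y)\overline{\vartheta(y)}.$$
The left side is the trace of $\sigma$ on the $\vartheta$-eigenspace of $U$. If the right side is nonzero, that eigenspace is nonzero. This proves (4).

Now suppose that $Q_\iota$ occurs in $\chi_\sigma$. Among the pairs $\kappa$ such that $Q_{\hat\kappa}$ occurs in $\chi_\sigma$ and $\mathcal O_{\hat\iota}\subseteq\overline{\mathcal O_\kappa}$, choose one with $\dim\mathcal O_\kappa$ maximal. By (G4), $\langle\Gamma_\kappa,\chi_\sigma\rangle\ne0$. By (4) and (G5), the $\mathbf G$-class containing $\mathcal O_\kappa$ has dimension at most $2A_\chi$. The same then holds for the $\mathbf G$-class containing $\mathcal O_{\hat\iota}$.

Let $\nu^\zeta$ be the column partition of $\mathcal O_{\hat\iota}$ on $V_\zeta$. Its column partition on $V$ is the componentwise sum $\nu=\sum_\zeta\nu^\zeta$. By (1),
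$$2A_\chi\ge\delta(n^2-\|\nu\|^2)-O(n).$$
Let $\lambda$ be the partitions given by Lemma 1 for $\hat\iota$. Then $E_\iota$ has a nonzero $W_\lambda$-fixed vector. The Euclidean norm is monotone for dominance, so
$$\|\nu\|\le\sum_\zeta\|\nu^\zeta\|\le\sum_\zeta\|m(\lambda)\|\le\ell(\lambda).$$
Now apply (2). ∎

### 4.2. Proof in Case II

**Lemma 3.** *Let $\psi$ be a unipotent character of a symplectic or orthogonal group of rank $m$. Let $(\alpha,\beta)$ be the bipartition of any symbol with the same multiset of entries as the symbol of $\psi$. Then*
$$A_\psi\ge m^2-\|\alpha\|^2-\|\beta\|^2-O(m^{3/2}).$$

*Proof.* List the entries as $z_1\ge\dots\ge z_N$. Put $z^0_i=\lfloor(N-i)/2\rfloor$ and $b=z-z^0$. Then $b_i\ge0$ and $\sum b_i=m$. The degree formulas [Ca, §13.8] give
$$A_\psi=m^2+O(m)+\sum_i(N-i)z_i-\sum_iz_i(z_i+1)-\sum_{1\le j\le N/2}\binom{N-2j}2 .$$
The three sums cancel when $z=z^0$. Since $N-i-2z^0_i\in\{0,1\}$, it follows that $A_\psi=m^2-\|b\|^2+O(m)$.

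Replace each row of the given symbol by $0,1,2,\dots$, keeping its length. Let $z^1$ be the decreasing list of the resulting entries. Then $z\ge z^1\ge z^0$ componentwise, and the rearrangement inequality gives $\|z-z^1\|^2\le\|\alpha\|^2+\|\beta\|^2$. Each entry of $z^1-z^0$ is at most the defect of the symbol, which is $O(\sqrt m)$. Therefore
$$\|b\|^2\le\|z-z^1\|^2+2m\max_i(z^1_i-z_i^0)\le\|\alpha\|^2+\|\beta\|^2+O(m^{3/2}).\qquad∎$$

**Step 1: reduction to a unipotent character.** By the Jordan decomposition of characters [DM, Ch. 13], we have $\chi=\pm R_{\mathbf M}^{\mathbf G}(\theta\psi)$. Here $\mathbf M$ is an $F$-stable Levi subgroup, $\psi$ is a unipotent character, and $\theta$ is a linear character that is trivial on unipotent elements.

The character formula [DM, Ch. 12] expresses $\chi_\sigma$ as a linear combination of the functions $R_{\mathbf K}^{\mathbf H}(\psi_\sigma)$. In this combination $(\mathbf M,\psi)$ runs over its $G$-conjugates with $\sigma\in\mathbf M$, and $\mathbf K=\mathbf H\cap\mathbf M$. Note that $\mathbf K$ is a Levi subgroup of both $\mathbf H$ and $\mathbf M$. The character formula for restriction gives
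$$\psi_\sigma=({}^*R_{\mathbf K}^{\mathbf M}\psi)_\sigma=({}^*R_{\mathbf K}^{\mathbf M}\psi)_1={}^*R_{\mathbf K}^{\mathbf M}(\psi_1).$$
The middle equality holds because unipotent characters of $\mathbf K^F$ are trivial on the central element $\sigma$.

By (G6), for one of these conjugates there are pairs $\kappa$ of $\mathbf M$ and $\kappa'$ of $\mathbf K$ with the following properties. The function $Q_\kappa$ occurs in $\psi_1$. The pairs $\iota,\kappa,\kappa'$ have a common cuspidal Levi subgroup $\mathbf L$. Finally, $E_{\kappa'}$ occurs in the restrictions of both $E_\kappa$ and $E_\iota$.

Write $W_{\mathbf M}$, $W_{\mathbf H}$ and $W_{\mathbf K}=W_{\mathbf M}\cap W_{\mathbf H}$ for the relative Weyl groups. Since centres are connected, $d=1$ on every factor.

**Step 2: a fixed vector for $E_\kappa$.** The nontrivial weight spaces of $Z^\circ(\mathbf L)$ on $V$ are lines, which come in dual pairs. Let $\Pi$ be a set partition of these lines that is stable under duality. Let $W_\Pi$ be generated by the reflections that interchange two non-dual lines in one part and simultaneously interchange their duals. Let $\|\Pi\|$ be the Euclidean norm of the list of part sizes.

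Write $\mathbf M$ as $\prod_t\mathrm{GL}_{m_t}$ times a symplectic or orthogonal group. Let $((\lambda^t)_t,(\alpha,\beta))$ be the label of $E_\kappa$. Then $E_\kappa$ has a nonzero vector fixed by
$$\prod_{t,i}S_{\lambda^t_i}\times\prod_iD_{\alpha_i}\times\prod_iD_{\beta_i}.$$
This group is $W_\Pi$ for a partition $\Pi$ with
$$\|\Pi\|^2=2\sum_t\|\lambda^t\|^2+4\|\alpha\|^2+4\|\beta\|^2.$$

We have $A_\chi=\frac12(\dim\mathbf G-\dim\mathbf M)+A_\psi$. By (G7), the factor $\mathrm{GL}_{m_t}$ contributes $\frac12(m_t^2-\|\lambda^t\|^2)$ to $A_\psi$, and Lemma 3 applies to the remaining factor. With (2), this gives
$$\log\chi(1)\ge\tfrac14(n^2-\|\Pi\|^2)-O(n^{3/2}).\tag{5}$$

**Step 3: a fixed vector for $E_\iota$.** Since $E_\kappa\subseteq\operatorname{Ind}_{W_\Pi}^{W_{\mathbf M}}1$, Mackey's formula shows that $E_{\kappa'}$ has a nonzero vector fixed by $W_{\mathbf K}\cap W_\Pi$, after $\Pi$ is replaced by a $W_{\mathbf M}$-conjugate. Hence $E_\iota$ has such a vector $v$.

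Let $\Pi_\zeta$ be the partition induced by $\Pi$ on the lines in $V_\zeta$. The reflections attached to these partitions lie in $W_{\mathbf K}\cap W_\Pi$, so they fix $v$. The triangle inequality gives $\|\Pi\|\le\sum_\zeta\|\Pi_\zeta\|$. For $\zeta\ne1$, take $\lambda$ to be the list of part sizes of $\Pi_\zeta$.

For $\zeta=1$, replace $v$ by a nonzero projection of $v$ to a joint eigenspace of the sign changes in this factor of $W_{\mathbf H}$. The eigencharacter is the product of the signs over some set $J$ of coordinates.

* A self-dual part of $\Pi_1$ of size $2a$ gives a group $D_a$ fixing the original vector. So $J$ contains all or none of its $a$ coordinates, and $D_a$ also fixes the projection.
* Two mutually dual parts of size $a$ give a group $S_a$. Suppose $b$ of their $a$ coordinates lie in $J$. The projection is fixed by $S_b\times S_{a-b}$ and by even sign changes within each of the two sets. So it is fixed by $D_b\times D_{a-b}$, and $(2b)^2+(2a-2b)^2\ge2a^2$.

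This defines $\lambda$ on the factor $\zeta=1$, with $2\|\lambda\|\ge\|\Pi_1\|$. Thus $W_\lambda$ fixes a nonzero vector of $E_\iota$, and $\|\Pi\|\le\ell(\lambda)$. Proposition 2 now follows from (5). ∎

## 5. Proof of Theorem F

Assume $\chi(g)\ne0$, and put $s=\operatorname{supp}(g)$.

**Step 1: reduction to two Green functions.** Let $f$ be the indicator function of the $\mathbf H^F$-class of $u$, scaled to have norm one. Then
$$|\langle\chi_\sigma,f\rangle|=|\chi(g)|\,|C_{\mathbf G^F}(g)|^{-1/2}.$$
Also $\langle\chi_\sigma,\chi_\sigma\rangle\le1$, because it is the contribution to $\langle\chi,\chi\rangle$ of the classes whose semisimple part is conjugate to $\sigma$.

The functions $w\mapsto\operatorname{tr}(w\phi,E_\iota)$ in a block are orthonormal, and $0<\det(q-w\phi)\le(q+1)^n$. By (G2), the coefficients of $\chi_\sigma$ and $f$ in the basis $(Q_\iota)$ therefore have absolute value at most $(q+1)^{n/2}$. There are $q^{O(n)}$ basis elements. Hence there are pairs $\iota,\kappa$ in one block, with $Q_\iota$ occurring in $\chi_\sigma$ and $Q_\kappa$ occurring in $f$, such that
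$$|\chi(g)|\le q^{\delta\|\mu\|^2/2+O(n)}\,|\langle Q_\iota,Q_\kappa\rangle|.\tag{6}$$

Take $\lambda$ from Proposition 2 for $\iota$, and take $\gamma$ from Lemma 1 for $\kappa$. By (G1), $\mathcal O_\kappa$ lies in the closure of the class of $u$. So $\mu^\zeta$ is dominated by $m(\gamma)$ for every $\zeta$.

**Step 2: common reflections.** Put $r=\dim Y\le n$. Expanding the denominator in (G2) gives
$$\langle Q_\iota,Q_\kappa\rangle=q^{-r}\sum_{j\ge0}q^{-j}\operatorname{tr}\big(\phi,\operatorname{Hom}_W(E_\kappa,E_\iota\otimes\mathrm{Sym}^jY)\big).$$
Let $j_0$ be the least $j$ for which this Hom space is nonzero. The coinvariant algebra of $W$ is the regular representation, so $j_0\le n^2$. The Hom space in degree $j_0+i$ has dimension at most $|W|\dim \mathrm{Sym}^{j_0}Y\cdot\dim \mathrm{Sym}^iY$. Thus
$$|\langle Q_\iota,Q_\kappa\rangle|\le|W|\,(j_0+1)^r\,2^r\,q^{-j_0}\le q^{-j_0+O(n^{3/2})}.\tag{7}$$

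We have $E_\kappa\subseteq\operatorname{Ind}_{W_\gamma}^W\mathrm{sgn}$ and $E_\iota\subseteq\operatorname{Ind}_{W_\lambda}^W1$. By Mackey's formula, $\mathrm{Sym}^{j_0}Y$ contains the sign character of $W_\gamma\cap wW_\lambda w^{-1}$ for some $w\in W$.

On each factor, these two subgroups come from two set partitions of the $k$ coordinates. Let $a_{ij}$ be the sizes of the intersections of their parts. The matrix $(a_{ij})$ has row sums $\gamma$ and column sums $\lambda$. The two subgroups have $c\sum\binom{a_{ij}}2$ reflections in common on this factor.

A polynomial negated by a reflection is divisible by the linear form defining its hyperplane. So $j_0$ is at least the total number of common reflections. Each factor accounts for $1/(c\delta)$ eigenvalues, and therefore
$$j_0\ge\frac\delta2\sum_\zeta c^2\sum_{i,j}a_{ij}^2-O(n).\tag{8}$$

**Step 3: convexity.** For each $\zeta$, let $a_i$ be the $i$th row of the corresponding matrix, and define
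$$x^\zeta_i=\frac c{\sqrt d}\,\|a_{\lceil i/d\rceil}\|+\rho_i .$$
Since $\|a_i\|\le\gamma_i$, we have $0\le x^\zeta\le m(\gamma)$ componentwise. Since $\sum_ia_i=\lambda$, the triangle inequality gives $\sum_{\zeta,i}x_i^\zeta\ge\ell(\lambda)$. By (3),
$$\sum_\zeta\|x^\zeta\|^2\le\sum_\zeta c^2\sum_{i,j}a_{ij}^2+O(n^{3/2}).$$

By dominance, after padding with zeros, there is a doubly stochastic matrix $P_\zeta$ with $\mu^\zeta=P_\zeta\,m(\gamma)$. Let $y$ be the concatenation of the vectors $P_\zeta x^\zeta$. Then
$$0\le y_i\le\mu_i,\qquad\sum y_i\ge\ell(\lambda),\qquad\|y\|^2\le\sum_\zeta\|x^\zeta\|^2.$$
Combining this with (6), (7) and (8) gives
$$\log|\chi(g)|\le\frac\delta2\sum_i(\mu_i^2-y_i^2)+O(n^{3/2}).$$

Discard the indices with $\mu_i=0$. Each $\mu_i-y_i^2/\mu_i$ is nonnegative, and $\mu_i\le n-s$. By Cauchy–Schwarz, $\sum y_i^2/\mu_i\ge(\sum y_i)^2/n$. Hence
$$\sum_i(\mu_i^2-y_i^2)\le(n-s)\sum_i\Big(\mu_i-\frac{y_i^2}{\mu_i}\Big)\le\Big(1-\frac sn\Big)\big(n^2-\ell(\lambda)^2\big).$$
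Proposition 2 now gives $\log|\chi(g)|\le(1-s/n)\log\chi(1)+O(n^{3/2})$. ∎

## 6. Characters of small degree

Let $V_0=\mathbb F_{\bar q}^{\,n}$ be the finite natural module, where $\bar q=q^2$ in the unitary case and $\bar q=q$ otherwise.

**Lemma 4.** *There is a character $\Theta$ of $G$ with the following properties.*

1. *For $j\le n/2$, we have $\langle\Theta^j,\Theta^j\rangle\le q^{O(j^2)}$.*
2. *If $\frac14\le\Lambda\le n^{3/4}$, every irreducible $\chi$ with $\chi(1)\le q^{n\Lambda}$ occurs in $\Theta^j$ for some $j=O(\Lambda)$.*

*Proof.* Take the character used to define levels in [GLT1] and [GLT2, §3]. It is a sum of at most two reducible Weil characters, and $|\Theta(x)|\le2|\ker(x-1\mid V_0)|$. So $\langle\Theta^j,\Theta^j\rangle$ is at most $4^j$ times the number of $G$-orbits on $V_0^{2j}$. By Witt's theorem this number is $q^{O(j^2)}$; see [GLT2, §2]. This proves the first property.

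For $\mathrm{SL}$, $\mathrm{SU}$, $\mathrm{Sp}$ and $\Omega$, the degree bounds in [GLT1, §1] and [GLT2, §3] imply the following for large $n$. If $1\le k\le n^{4/5}$ and $\chi(1)<q^{nk/3}$, then $\chi$ occurs in $\Theta^j$ for some $j\le3k$. This gives the second property for these groups.

It remains to consider characters of spin groups, with $q$ odd, that are nontrivial on the kernel $\langle z\rangle$ of the action on $V$. We show that they are too large to satisfy the hypothesis.

Let $\theta$ be such an irreducible character of $\mathrm{Spin}_N^\pm(q)$, with $N$ large. It is nontrivial on the unipotent radical $\mathbb F_q^{N-2}$ of the stabilizer of a singular line. A nontrivial linear character of this radical corresponds to a nonzero vector. Its orbit has size at least $q^{N-4}$, and its stabilizer contains a group $\mathrm{Spin}^\pm_{N-4}(q)$ containing $z$. The corresponding eigenspace gives a character of this smaller group that is nontrivial on $z$ and has degree at most $q^{4-N}\theta(1)$. Iterating $\lfloor n/8\rfloor$ times from $N=n$ gives $\chi(1)\ge q^{n^2/20}$, which exceeds $q^{n^{7/4}}$. ∎

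**Proposition 5.** *For all $x\in G$ and $\chi\in\operatorname{Irr}(G)$, we have $|\chi(x)|\le\chi(1)^{1-\operatorname{supp}(x)/n+O(n^{-1/4})}$.*

*Proof.* We may assume $\chi\ne1$. Write $\chi(1)=q^{n\Lambda}$, so $\Lambda\ge\frac14$. If $\Lambda\ge n^{3/4}$, apply Theorem F.

Otherwise choose an integer $k$ with $n^{3/4}\le k\Lambda\le2n^{3/4}$. By Lemma 4, $\chi^k$ is contained in $\Theta^{j}$ for some $j=O(n^{3/4})$. So $\chi^k$ has at most $q^{O(n^{3/2})}$ irreducible constituents, counted with multiplicity. Each has degree at most $\chi(1)^k$. Applying Theorem F to each of them gives
$$|\chi(x)|^k\le q^{O(n^{3/2})}\chi(1)^{k(1-\operatorname{supp}(x)/n)}.$$
Since $\chi(1)^k\ge q^{n^{7/4}}$, the result follows on taking $k$th roots. ∎

## 7. Elements of small support

**Lemma 6.** *Let $g$ have support $s\ge1$, and let $t\ge1$ satisfy $T=ts\le n/10$. Let $X$ be a product of $t$ independent uniform conjugates of $g$. Then $\operatorname{supp}X\le T$, and for $b\ge0$,*
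$$\mathbb P(\operatorname{supp}X\le T-b)\le2\,(nq^{2T+5-n})^{b/2}.$$

*Proof.* The eigenvalue $\zeta$ belonging to the largest eigenspace of $g$ is unique, so it lies in $\mathbb F_{\bar q}$. On $V_0$, write $X=\zeta^th_1\cdots h_t$, where $h_i-1$ has rank $s$. Let $I_i$ and $K_i$ be the image and kernel of $h_i-1$. The map
$$h_1\cdots h_t-1=\sum_i(h_i-1)h_{i+1}\cdots h_t$$
factors as $V_0\to\bigoplus I_i\to V_0$. The first arrow has kernel $\bigcap K_i$, and the second has image $\sum I_i$. The rank of the composite is at most $T$, so it equals $\operatorname{supp}X$. Therefore
$$\operatorname{supp}X\ge T-b_1-b_2,\qquad b_1=T-\dim\textstyle\sum I_i,\qquad b_2=T-\operatorname{codim}\bigcap K_i.$$

The stabilizer in $G$ of $i\le n/10$ independent vectors has orbits of size at least $\bar q^{\,n-i-5}$ on the vectors outside their span. This is clear for $\mathrm{SL}$. For the other groups, prescribing $i$ inner products defines an affine space of dimension $n-i$ whose direction contains a hyperbolic plane. At least $\bar q^{\,n-i-2}-\bar q^{\,i}$ of its vectors lie outside the span and have any given admissible norm. By Witt's theorem they form one orbit of the stabilizer in the full isometry group. The image of $G$ has index at most $\bar q^{\,2}$ in that group, which gives the claim.

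Each $I_i$ is an independent uniform translate of one fixed subspace. Fix a basis of that subspace and reveal the $T$ translated basis vectors one at a time. Given the earlier vectors, each lies in their span with probability at most $\bar q^{\,2T+5-n}\le q^{2T+5-n}$. Hence $\mathbb P(b_1\ge a)\le(nq^{2T+5-n})^a$.

The same argument in $V_0^*$ applies to $b_2$. If $\operatorname{supp}X\le T-b$, then one of $b_1,b_2$ is at least $b/2$. ∎

**Proof of Theorem A.** Assume $\chi\ne1$ and $s=\operatorname{supp}(g)\ge1$. Write $\chi(1)=q^{n\Lambda}$, so $\frac14\le\Lambda\le\frac n2$. Put
$$(T_0,\eta)=\begin{cases}(n/20,\ n^{-1/4})&\text{if }\Lambda\le n/4,\\ (n^{3/4},\ n^{-1/2})&\text{if }\Lambda>n/4.\end{cases}$$
In both cases $n\eta/T_0=O(n^{-1/4})$. Proposition 5 in the first case, and Theorem F in the second, give
$$|\chi(x)|/\chi(1)\le\chi(1)^{-\operatorname{supp}(x)/n+O(\eta)}\qquad(x\in G).\tag{9}$$
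This proves the theorem when $s\ge T_0$.

Otherwise choose $t$ with $T_0\le T=ts\le2T_0$, and let $X$ be as in Lemma 6. By Schur's lemma, $(\chi(g)/\chi(1))^t=\mathbb E\,\chi(X)/\chi(1)$. So (9) and Lemma 6 give
$$\Big|\frac{\chi(g)}{\chi(1)}\Big|^t\le\chi(1)^{-T/n+O(\eta)}\sum_{b=0}^T2\,\big(nq^{2T+5-n+2\Lambda}\big)^{b/2}.$$
If $\Lambda\le n/4$, the quantity in parentheses is at most $1$, so the sum is at most $2n$. If $\Lambda>n/4$, that quantity is at most $nq^{2T+5}$, so the sum is $q^{O(n^{3/2})}$. In both cases the sum is $\chi(1)^{O(\eta)}$.

Taking $t$th roots, the exponent of $\chi(1)$ becomes
$$-\frac sn+O\Big(\frac{\eta s}T\Big)=-\big(1-O(n^{-1/4})\big)\frac sn.\qquad∎$$

## 8. Mixing

**Lemma 7.** *For large $n$, we have $\sum_{\chi\ne1}\chi(1)^{-n^{-1/4}}\le q^{-n^{3/4}/6}$, where $\chi$ runs over $\operatorname{Irr}(G)$.*

*Proof.* Characters of degree greater than $q^{n^{4/3}}$ contribute at most $q^{O(n)-n^{13/12}}$. For an integer $1\le\Lambda\le\lceil n^{1/3}\rceil$, consider the characters with $q^{n(\Lambda-1)}<\chi(1)\le q^{n\Lambda}$. By Lemma 4 there are $q^{O(\Lambda^2)}$ of them, and each has degree at least $q^{n\Lambda/4}$. They contribute at most $q^{-\Lambda n^{3/4}/5}$. Now sum over $\Lambda$. ∎

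**Proof of Theorem B.** Support is subadditive, as one sees by intersecting eigenspaces. In part (i), taking $C'\ge1$, the element $X$ therefore has an eigenspace of dimension at least $n^{3/4}$. By (1), each class of $G$ with such an eigenspace has density at most $q^{-n^{3/2}/2+O(n)}$. There are $q^{O(n)}$ classes, and the condition is invariant under multiplication by the centre. This proves (i).

Put $r_\chi=\prod_i\chi(g_i)/\chi(1)$. Theorem A gives $|r_\chi|\le\chi(1)^{-(1-Cn^{-1/4})\Sigma/n}$. By Fourier inversion and Plancherel's formula,
$$|S|\,\mathbb P(X=x)-1=\sum_{\chi\ne1}\chi(1)\,r_\chi\,\overline{\chi(x)},\qquad d_{L^2}^2=\sum_{\chi\ne1}\chi(1)^2|r_\chi|^2,$$
where $\chi$ runs over $\operatorname{Irr}(S)\subseteq\operatorname{Irr}(G)$. Take $C'$ sufficiently large. Under the hypothesis of (ii), each term of the second sum is at most $\chi(1)^{-n^{-1/4}}$. Under the hypothesis of (iii), the same bound holds for the absolute value of each term of the first sum, after applying Theorem A also to $x$. Lemma 7 and the inequality $2d_{TV}\le d_{L^2}$ finish the proof. ∎

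**Proof of Corollary C.** The inequalities follow from Theorem B(i) and (ii).

In a simple group of Lie type, Gluck [Gl] bounds all nontrivial character ratios by $O(q^{-1/2})$, and also by an absolute constant smaller than $1$. In bounded rank the group has order $q^{O(1)}$, so mixing times are bounded. A sequence with $t_{\rm mix}(1/4)\to\infty$ therefore eventually consists of classical groups with $n\to\infty$. The upper bound forces $n/s\to\infty$. Then $t_{\rm mix}(\alpha)\sim n/s$ for every $\alpha$, which is cutoff. ∎

**Proof of Corollary D.** The state space is $\mathcal X=\mathrm{SL}_n(q)/\mathrm{Sp}_n(q)$. The algebra of $\mathrm{Sp}_n(q)$-bi-invariant functions on $\mathrm{GL}_n(q)$ is commutative [BKS]. So is its subalgebra supported on $\mathrm{SL}_n(q)$, and hence $\mathbb C[\mathcal X]$ is multiplicity free. Thus
$$4d_{TV}^2\le\sum_{\chi\ne1}\chi(1)\,|\chi(g)/\chi(1)|^{2t}.$$
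Theorem A and Lemma 7 give the upper bound.

For the lower bound we may assume $t\ge1$, so that $s<n/2$. The product of the steps is then a scalar in $\mathbb F_q$ times a matrix $h$ with $\operatorname{rank}(h-1)\le ts$. So the current form differs from a scalar multiple of the initial form by an alternating form of rank at most $2ts$. The radical of this difference has dimension at least $a=\lceil n^{3/4}\rceil$.

Choosing an $a$-dimensional subspace of the radical shows that there are at most $4q^{\binom n2-\binom a2}$ such alternating forms. Since $|\mathcal X|\ge q^{\binom n2-1}/4$, the walk is confined to a set of density at most $16q^{2-\binom a2}$. ∎

**Proof of Corollary E.** Put $s=\operatorname{supp}(g)$. By (1), $(n-s)^2\le\alpha n^2+O(n)$. Hence $1-s/n\le\sqrt\alpha+O(n^{-1/2})$, and Theorem A applies. ∎

The exponent $\sqrt\alpha$ is attained asymptotically by the example after Theorem A, when $g$ has exactly one nontrivial Jordan block.
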